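\documentclass[twoside,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CP}{{\mathbf{CP}}^2}
\newcommand{\CPb}{\overline{\mathbf{CP}}{}^2}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\R}{\mathbf R}

\begin{document}

\title{Exotic smooth structures that survive stabilization by $S^2\times T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exotic smooth structure $K3\sharp\CPb$ on $3\CP\sharp 20\CPb$ becomes
standard after one connected sum with $S^2\times S^2$. We prove that it stays
exotic after connected sum with $S^2\times T^2$, or with any other irrational
ruled surface. The Seiberg--Witten invariants of these sums vanish. We detect
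them by a mod $3$ obstruction attached to a three-dimensional moduli space of
non-abelian monopoles.
\end{abstract}

\maketitle

\section{Introduction}

Gauge theory has produced exotic smooth structures on smaller and smaller
simply connected $4$-manifolds. For $b_2^+=3$, the blown-up $K3$ surface is a
classical exotic copy of $3\CP\sharp20\CPb$ (\cite{dk}). J.~Park found
infinitely many smooth structures on $3\CP\sharp n\CPb$ for $n=8$ (\cite{p}),
Akhmedov and D.~Park reached $n=4$ (\cite{ap}), and Baykur has recently
reached $n=3$ (\cite{by}).

Much less is known about the behavior of such structures under connected sum.
By Wall's theorem, they all become standard after adding sufficiently many
copies of $S^2\times S^2$ (\cite{w}). For $K3\sharp\CPb$ one copy is enough,
because $K3\sharp\CP$ is already standard (\cite{mo}, see also \cite{g}).
The Bauer--Furuta invariant shows that exotic structures can survive a sum
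with a few special manifolds of positive $b_2^+$, such as $K3$ (\cite{bf},
\cite{ba}). It vanishes, however, as soon as a summand has both $b_2^+>0$ and
positive scalar curvature, and every ruled surface is of this kind. There are
exotic diffeomorphisms (\cite{l}) and exotic manifolds with boundary
(\cite{k}) which survive one copy of $S^2\times S^2$. Assuming an announced
computation for certain homotopy $4$-spheres $\Sigma$, Akhmedov and D.~Park
also deduce that $(S^2\times S^2)\sharp\Sigma$ is exotic (\cite{ap2}).

In this paper we show that, among $S^2$-bundles over oriented surfaces, only
the two bundles over the sphere destroy the classical example. We do not use
the announced results.

\begin{theorem}\label{main}
Let $R$ be an oriented $S^2$-bundle over a closed oriented surface of genus
at least one. For every $\ell\ge0$, the manifold $K3\sharp\ell\CPb\sharp R$
contains no smoothly embedded $2$-sphere of positive square. Consequently,
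for $\ell\geq1$ the manifolds
\[
K3\,\sharp\,\ell\CPb\sharp\, R\qquad\text{and}\qquad
3\CP\sharp\,(19+\ell)\CPb\sharp\, R
\]
are homeomorphic but not diffeomorphic.
\end{theorem}

Both manifolds, and all their finite covers, contain homologically essential
spheres of square zero, so all their Seiberg--Witten invariants vanish.

The proof uses the non-abelian monopole equations of Pidstrigach--Tyurin and
Okonek--Teleman (\cite{pt}, \cite{ot}). We choose bundles on $K3$ and on
$S^2\times T^2$ which carry exactly one solution each. On the connected sum
the moduli space is then the $3$-sphere of gluing parameters. A sphere of
positive square would allow us to deform the equations until no solution is
left. The $3$-sphere would thus bound a $4$-dimensional moduli space, and we
exclude this by computing first Pontryagin numbers modulo $3$.

The idea of extracting torsion information from a gluing parameter goes back
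to Fintushel and Stern (\cite{fs}, see also \cite{s}) and to Bauer
(\cite{ba}). Bauer's circle represents the Hopf element of order two. Our
$3$-sphere plays the same role for the $3$-torsion in the third stable stem.

\section{Non-abelian Monopoles}

Let $X$ be a closed connected oriented Riemannian $4$-manifold, with a
spin$^c$ structure $W^\pm$ and a $U(2)$-bundle $E$. Put $V^\pm=W^\pm\otimes E$
and
\[
\Lambda=c_1(W^+)+c_1(E),\quad k=c_2(E)-\tfrac14c_1(E)^2,\quad
\iota=\frac{\Lambda^2-\sigma}{8},\quad \epsilon=\frac{e+\sigma}{2},
\]
where $e$ and $\sigma$ are the Euler characteristic and signature. We call $k$
the \emph{charge}. Fix connections on $\det W^+$ and $\det E$. A
\emph{configuration} $c=(A,\phi)$ consists of a connection $A$ on $E$ inducing
the fixed one on $\det E$, and a section $\phi$ of $V^+$. The gauge group
consists of the sections of $SU(E)$. Writing $F_A$ for the trace-free
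curvature, we consider the equations
\begin{equation}\label{eq}
\Phi(A,\phi):=\big(F_A^+-q(\phi),\ D_A\phi+\theta\phi\big)=0 .
\end{equation}
Here $\theta:V^+\to V^-$ is a real linear bundle map and
$q:V^+\to\Lambda^+\otimes\su(E)$ is a real quadratic one. Both must be
$SU(E)$-equivariant, and $q$ must satisfy
$\langle q(\phi)\cdot\phi,\phi\rangle>0$ for $\phi\ne0$, where the dot is
Clifford multiplication.

The \emph{standard} choice is $\theta=0$ and $q(\phi)=(\phi\phi^*)_{00}$, the
component of $\phi\phi^*$ which is trace-free in both factors. It gives the
$PU(2)$-monopole equations of \cite{t} and \cite{fl}. We do not require
$(q,\theta)$ to respect multiplication of $\phi$ by unit complex numbers, and
this makes transversality elementary.

A \emph{parameter} is a choice of the metric, the two fixed connections, $q$
and $\theta$. The space of parameters is path connected. Let $M_k$ be the
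moduli space of solutions. For an integer $j$, let $M_{k-j}$ be the moduli
space for the bundle with the same $c_1$ and with $c_2$ lowered by $j$.

Let $\delta_c\xi=(-d_A\xi,\xi\phi)$ be the infinitesimal gauge action, and put
$\cD_c=(\delta_c^*,d\Phi_c)$. Up to terms of order zero, $\cD_c$ is the sum of
the anti-self-duality operator and $D_A$. Its real index is
\begin{equation}\label{dim}
d=(8k-3\epsilon)+2(2\iota-k)=6k+4\iota-3\epsilon .
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $k<0$, every solution has $\phi\not\equiv0$. The gauge group
acts freely on configurations with $\phi\not\equiv0$.
\item[(b)] After a generic perturbation of $(q,\theta)$ supported in any given
nonempty open set, $\cD_c$ is onto at every solution with $\phi\not\equiv0$.
The same holds in the parametrized sense for paths of parameters with regular
endpoints. The resulting manifolds are orientable.
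\item[(c)] Any sequence of solutions of charge $k$, for convergent parameters,
has a subsequence which converges modulo gauge, smoothly off a finite set, to
a solution of charge $k-j$ with $j\ge0$. If $j=0$, it converges smoothly
everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Chern--Weil formula
\begin{equation}\label{cw}
8\pi^2k=\|F_A^-\|^2-\|F_A^+\|^2
\end{equation}
gives the first claim. The second holds because an element of $SU(2)$ which
fixes a nonzero vector is the identity.

(b) The group $SU(2)$ acts simply transitively on the unit sphere of
$\mathbf C^2$. Hence, at a point where $\phi\neq0$, the variations
$(\dot q(\phi),\dot\theta\phi)$ take every possible value. By unique
continuation, $\phi$ is nonzero somewhere in the given open set. An element of
$\operatorname{coker}d\Phi$ orthogonal to all variations therefore vanishes on
an open set, and then everywhere, again by unique continuation. Now apply the
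Sard--Smale theorem. The determinant line is orientable because $D_A$ is
complex linear and the anti-self-duality operator has orientable determinant
line (\cite{d}).

(c) This is proved as for the standard equations (\cite{fl}). Apply the
Weitzenb\"ock formula to $D_A^2\phi=-D_A(\theta\phi)$. It gives
\[
\tfrac12\Delta|\phi|^2+|\nabla_A\phi|^2+c_0|\phi|^4
\le C|\phi|^2+C|\phi||\nabla_A\phi|,\qquad c_0>0 .
\]
The scalar curvature enters $C$ only through its lower bound. By the maximum
principle, $\phi$ and $F_A^+$ are uniformly bounded, so (\ref{cw}) bounds the
energy $\|F_A\|^2$.

On a ball of small energy we use Uhlenbeck's Coulomb gauge. The bound on
$F_A^+$ gives interior $L^p_1$ bounds on $A$ for every $p$, and (\ref{eq})
then bounds all derivatives. This gives convergence off a finite set. The
limit has finite energy and bounded spinor. By \cite{u} it extends as a weak
solution of class $L^2_1$, which is smooth by the same estimates. Since
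$\|F_A^+\|^2$ converges, (\ref{cw}) shows that the charge drops by the lost
energy divided by $8\pi^2$.
\end{proof}

The prime $3$ enters through the following computation.

\begin{proposition}\label{index}
Let $P$ be a closed oriented $4$-manifold. Let $\mathbb E\to P\times X$ be a
$U(2)$-bundle which restricts to $E$ on each copy of $X$ and whose determinant
is pulled back from $X$. Put $z=c_2(\mathbb E)-\frac14c_1(\mathbb E)^2$ and
$n=z[P\times\mathrm{pt}]$. For any family of configurations on $\mathbb E$,
the index bundle of $\cD$ satisfies
\begin{equation}\label{p1}
p_1(\operatorname{Ind}\cD)[P]=-\tfrac52\,z^2[P\times X]+(4\epsilon-2\iota)\,n .
\end{equation}
If $d$ and $\epsilon$ are divisible by $3$, then so is this integer.
\end{proposition}

\begin{proof}
For a real bundle, $p_1$ is $ch_2$ of the complexification. For the real
bundle underlying a complex one, it is $2ch_2$. We have
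\[
ch(\su(\mathbb E)\otimes\mathbf C)=3-4z+\tfrac43z^2,\qquad
ch(\mathbb E)=e^{c_1(E)/2}\big(2-z+\tfrac1{12}z^2\big).
\]
By the index theorem for families (\cite{as}), the complexified index of the
anti-self-duality operator has Chern character
\[
-\int_X(2+\epsilon\,[\mathrm{pt}])\big(3-4z+\tfrac43z^2\big),
\]
and the index of $D_A$ has Chern character
$\int_Xe^{\Lambda/2}\hat A(X)(2-z+\frac1{12}z^2)$. Their contributions to
$p_1$ are $-\frac83z^2[P\times X]+4\epsilon n$ and
$\frac16z^2[P\times X]-2\iota n$. This proves (\ref{p1}).

All these quantities lie in $\mathbf Z[\frac12]$, so we may reduce them modulo
$3$. By (\ref{dim}), the hypothesis gives $\iota\equiv0$. The class $-4z$ is
the Pontryagin class of an $SO(3)$-bundle, so its first Steenrod power is
twice its square. Thus $\mathcal P^1z=z^2$. Wu's formula on the closed
oriented $8$-manifold $P\times X$ says that
$\mathcal P^1z=p_1(P\times X)\,z$ (\cite[\S19]{ms}). This is zero, since
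$p_1=3\sigma$ on each factor. Hence $z^2[P\times X]\equiv0$.
\end{proof}

\section{The Main Construction}

Fix integers $a\ge2$ and $g\ge1$ with
\begin{equation}\label{cong}
a\equiv g+1\not\equiv1\pmod 3 .
\end{equation}
Theorem~\ref{main} will come from the case $(a,g)=(2,1)$.

Let $E(a)$ be a simply connected elliptic surface with a section and with
holomorphic Euler characteristic $a$. Let $X_1$ be its blow-up at $\ell$
points off the section. Let $X_2=\mathbf{CP}^1\times\Sigma_g$, ruled over a
curve $\Sigma_g$ of genus $g$. Denote by $F_i$ a fiber of $X_i$ and by $K_i$
the canonical class. Let $S_i$ be a section, with $S_1^2=-a$ and $S_2^2=0$.
For a large integer $N$, put
\[
H_1=\cO\big(S_1-(a-1)F_1\big),\qquad H_2=\cO(S_2+NF_2),\qquad
E_i=\cO\oplus H_i .
\]
We use the canonical spin$^c$ structures, so that $\Lambda_i=H_i-K_i$. Then
\[
\begin{array}{lll}
k_1=(3a-2)/4,&\quad\iota_1=(3a+6)/8,&\quad\epsilon_1=2a,\\[2pt]
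k_2=-N/2,&\quad\iota_2=3(N+2-2g)/4,&\quad\epsilon_2=2-2g .
\end{array}
\]
By (\ref{dim}), $d=0$ on both surfaces.

We recall the Kobayashi--Hitchin correspondence (\cite[\S2]{t}, \cite{ot}).
Consider the standard equations on a K\"ahler surface with K\"ahler class
$\omega$, where $\det E$ carries the Chern connection of a holomorphic line
bundle $H$. Write $\phi=(\alpha,\beta)\in\Omega^0(E)\oplus\Omega^{0,2}(E)$.
Every solution defines a holomorphic bundle $\cE$ with determinant $H$, and
has $\alpha=0$ or $\beta=0$.
\begin{itemize}
\item Solutions with $\alpha\ne0$ correspond bijectively to isomorphism
classes of holomorphic pairs $(\cE,\alpha)$ with
$2D\cdot\omega<H\cdot\omega$, where $D$ is the divisorial part of the zero set
of $\alpha$.
\item Solutions with $\beta\neq0$ correspond in the same way to pairs on
$K\otimes\cE^*$.
\item If $\phi=0$, then $\cE$ is polystable.
\end{itemize}

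We call a parameter \emph{flat} on a ball if the metric and the fixed
connections are flat there and $(q,\theta)$ is standard there.

\begin{lemma}\label{models}
For $i=1,2$ there is a parameter on $X_i$, flat on a ball of radius $3$, such
that $M_{k_i}$ is a single point $[b_i]$, the operator $\cD_{b_i}$ is
invertible, and $M_{k_i-j}$ is empty for all $j>0$.
\end{lemma}

\begin{proof}
We drop the index $i$. First we check that $H^{-1}$ has no cohomology. On
$X_2$, it restricts to $\cO(-1)$ on each fiber. On $X_1$, the only nonzero
direct image of $\cO(-S_1)$ on the base is $R^1=\cO(-a)$, so the only one of
$H^{-1}$ is $R^1=\cO(-1)$.

Take $\omega=\omega_0+tF$ with $\omega_0$ K\"ahler and $t$ large. Since
$H\cdot F=1$ and $K\cdot F\le0$, we have $H\cdot\omega>0$ and
$(2K-H)\cdot\omega<0$. Moreover every effective divisor $D$ with
$2D\cdot\omega\le H\cdot\omega$ is contained in fibers. By cutting off local
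potentials and rescaling, we make the K\"ahler metric and the Chern connection
of $H$ flat on a ball of radius $3$. We use the standard equations.

Consider a solution with $c_2(\cE)\le0$. Since $(2K-H)\cdot\omega<0$, we have
$\beta=0$. Suppose that $\cE$ has a nonzero section $\alpha$ whose divisor $D$
satisfies $2D\cdot\omega\le H\cdot\omega$. There is an exact sequence
\[
0\to\cO(D)\to\cE\to H(-D)\otimes I_Z\to0
\]
with $Z$ finite. As $D$ lies in fibers,
$c_2(\cE)=D\cdot S-D^2+\operatorname{length}Z$. All three terms are
nonnegative, so all vanish. By Zariski's lemma, $D^2=0$ means that $D$ is a
rational combination of whole fibers, and then $D\cdot S=0$ forces $D=0$. The
sequence splits because $H^1(H^{-1})=0$. Hence
\[
c_2(\cE)=0,\qquad(\cE,\alpha)\cong\big(\cO\oplus H,(1,0)\big).
\]
This pair satisfies the stability inequality, so it gives exactly one
solution $b$.

There are no solutions with $\phi=0$. On $X_2$ this follows from $k_2<0$. On
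$X_1$, Riemann--Roch gives $\chi(\cE)=2-c_2(\cE)>0$. If $\cE$ were polystable,
then $K\otimes\cE^*$, having negative degree, would have no sections. So $\cE$
would have a section, with $2D\cdot\omega\le H\cdot\omega$. By the above,
$\cE\cong\cO\oplus H$, which is not polystable.

Finally let $(\dot A,\dot\alpha,\dot\beta)\in\ker\cD_b$. Two of the linearized
equations are
\[
\bar\partial\dot A^{0,1}=c_0(\dot\beta\alpha^*)_0,\qquad
\bar\partial\dot\alpha+\dot A^{0,1}\alpha+\bar\partial^*\dot\beta=0,
\]
with $c_0>0$. Apply $\bar\partial$ to the second and pair with $\dot\beta$. We
get $c_0\|(\dot\beta\alpha^*)_0\|^2+\|\bar\partial^*\dot\beta\|^2=0$, so
$\dot\beta=0$. With the $L^2$ metrics suitably scaled, the equations now say
that $(\dot A^{0,1},\dot\alpha)$ is a harmonic $1$-cochain in the Dolbeault
resolution of the complex $\operatorname{End}_0\cE\to\cE$, $T\mapsto T\alpha$.
This map is onto with kernel $H^{-1}$, so the complex has no hypercohomology.
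Thus $\cD_b$ is injective, and its index is zero.
\end{proof}

Put $X=X_1\sharp X_2$, with $\Lambda=\Lambda_1+\Lambda_2$ and $k=k_1+k_2$. We
take $N$ so large that $k<0$. By (\ref{dim}) and (\ref{cong}),
\begin{equation}\label{three}
d=3,\qquad \epsilon=2a-2g+1\equiv0\pmod3 .
\end{equation}

Next we determine $M_k$ for a small neck. The method is the usual one for
instantons on a connected sum (\cite[Ch.~7]{dk}). We give the details because
we need the framing of the moduli space.

Let $x_i$ be the center of the flat ball in $X_i$, and let $r$ be the distance
from $x_i$. Fix a cut-off function $\chi(r)$ equal to $1$ for $r\le1$ and to
$0$ for $r\ge2$. For small $\lambda>0$, remove the two balls $\{r<\lambda\}$,
multiply the metrics by $(1+\lambda^2\chi/r^2)^2$, and identify the boundary
spheres to a \emph{central sphere}. Call the result $X_\lambda$. On the
\emph{neck} $\{r\le1\}$ the metric is
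\[
f^2(dt^2+g_{S^3}),\qquad f=r+\lambda^2/r=2\lambda\cosh t,
\]
which is scalar flat. Extend $f$ to a positive function which is bounded above
and below off the neck, uniformly in $\lambda$.

The scalar curvature of $X_\lambda$ is uniformly bounded, so the proof of
Lemma~\ref{basic}(c) applies as $\lambda\to0$. It gives the following
statement, which holds for any two manifolds with parameters flat on a ball.

\smallskip\noindent
$(*)$ \emph{A sequence of solutions on $X_\lambda$ of charge at most $k$, with
$\lambda\to0$, subconverges off a finite set to solutions on the two summands
whose charges add up to at most $k$. If they add up to $k$, no energy is
lost.}
\smallskip

Fix $SU(2)$-frames of $E_i$ over the balls. In these frames, cut off the
connection form and the spinor of $b_i$, so that they vanish for $r\le2\lambda$
and are unchanged for $r\ge3\lambda$. For $\gamma\in SU(2)$, glue the bundles
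so that a vector with coordinates $v$ on the side of $X_1$ has coordinates
$\gamma v$ on the side of $X_2$. We use the latter coordinates on the whole
neck. This gives a configuration $b_\gamma$ on $X_\lambda$.

For $u=(\dot A,\dot\phi)$, let $\|u\|$ be the scale-invariant $C^{1,1/2}$ norm
whose leading term is $\sup f^{1/2}|u|$. On the target of $\cD$ we use the
scale-invariant $C^{0,1/2}$ norm with leading term $\sup f^{3/2}|\cdot|$. In
these norms the quadratic part of $\Phi$ is bounded uniformly in $\lambda$.
Near the neck $\Phi(b_\gamma)$ is $O(\lambda^2/r^3)$, and elsewhere it
vanishes, so
\[
\|\Phi(b_\gamma)\|=O(\lambda^{1/2}).
\]
Define $L(u)\in\su(2)$ as $\lambda^{1/2}$ times the mean value of the normal
component of $\dot A$ over the central sphere. This functional is uniformly
bounded.

\begin{lemma}\label{linear}
For small $\lambda$, the operator $(\cD_{b_\gamma},L)$ is invertible, and its
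inverse is bounded independently of $\lambda$ and $\gamma$.
\end{lemma}

\begin{proof}
The index is zero, so it suffices to prove a uniform lower bound. Suppose that
$\lambda_j\to0$, $\|u_j\|=1$ and $(\cD u_j,Lu_j)\to0$. By the Schauder
estimates there are points $y_j$ at which $f^{1/2}|u_j|$ is bounded below.
Rescale by $f(y_j)$ and pass to a subsequence. We obtain a nonzero limit $u$
in one of three situations.

(i) $f(y_j)$ is bounded below. Then $\cD_{b_i}u=0$ on $X_i-\{x_i\}$ and
$u=O(r^{-1/2})$. The singularity is removable, which contradicts the
invertibility of $\cD_{b_i}$.

(ii) $f(y_j)\to0$ and $f(y_j)/\lambda_j\to\infty$. Then $u$ is harmonic on
$\R^4-\{0\}$ and is $O(r^{-1/2})$ at both ends. Hence $u=0$.

(iii) $f(y_j)/\lambda_j$ is bounded. Then $u=(\dot A,\dot\phi)$ lives on
$\R\times S^3$ with the metric $(2\cosh t)^2(dt^2+g_{S^3})$, and
$d^*\dot A=d^+\dot A=0$ and $D\dot\phi=0$. The flux of $\dot A$ through $S^3$
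is zero. The Euclidean operator has no homogeneous solution of degree in
$(-3,0)$, so on the two asymptotically Euclidean ends the decay $O(r^{-1/2})$
improves to $O(r^{-5/2})$. We may therefore integrate by parts. Scalar
flatness gives $\dot\phi=0$, and $\int d\dot A\wedge d\dot A=0$ gives
$d\dot A=0$. So $\dot A=dh$, where $h$ is harmonic and has a limit at each end.
As the flux vanishes, $\int|dh|^2=0$. Hence $u=0$.
\end{proof}

This proof does not use that the $b_i$ are solutions, and it is uniform over
compact families of configurations. It also remains valid if $\cD_{b_1}$ is
made invertible by adding finitely many rows and columns supported away from
$x_1$, and the same ones are added on $X_\lambda$.

\begin{proposition}\label{glue}
For small $\lambda$, the spaces $M_{k-j}$ with $j>0$ are empty, and $M_k$ is
regular and diffeomorphic to $SU(2)$. The framing $L:\ker\cD\to\su(2)$ of its
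tangent bundle is homotopic, up to sign, to the framing
$\dot\gamma\mapsto\dot\gamma\gamma^{-1}$.
\end{proposition}

\begin{proof}
The first claim follows from $(*)$ and Lemma~\ref{models}. By
Lemma~\ref{linear} and the contraction principle, for each $\gamma$ there is a
unique $u_\gamma$, in a ball of radius independent of $\lambda$, with
\[
\Phi(b_\gamma+u_\gamma)=0,\qquad \delta^*_{b_\gamma}u_\gamma=0,\qquad
Lu_\gamma=0 .
\]
It depends smoothly on $\gamma$, it has norm $O(\lambda^{1/2})$, and $(\cD,L)$
is invertible at $b_\gamma+u_\gamma$. We show that
$\gamma\mapsto[b_\gamma+u_\gamma]$ is the required diffeomorphism.

\smallskip
\emph{Step 1: gauge fixing.} For small $\eta\in\su(2)$, we identify
$b_{\exp(\eta)\gamma}$ with the result of applying $\exp(\chi\eta)$ to
$b_\gamma$ on the half $X_1$ only. This is smooth, because $b_\gamma$ vanishes
near the central sphere. Let $v(\eta)$ be its derivative at $\eta=0$. For a
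section $\xi$ of $\su(E)$ put
\[
w=\delta\xi-v(\eta),\qquad G(\xi,\eta)=(\delta^*w,Lw).
\]
On each half we have $w=\delta\tilde\xi$, where $\tilde\xi=\xi-\chi\eta$ on the
first half and $\tilde\xi=\xi$ on the second.

Each half contains a fixed point at which $\phi\ne0$, and there $w$ controls
$\tilde\xi$. Since $f^{-1/2}$ has bounded integral along radial paths,
integration gives $\sup|\tilde\xi|\le C\|w\|$. The jump of $\tilde\xi$ is
$\eta$, so also $|\eta|\le C\|w\|$. Moreover
$d\Phi(w)=\tilde\xi\cdot\Phi(b_\gamma)$ has norm $O(\lambda^{1/2})\|w\|$.
Lemma~\ref{linear} now gives
\[
|\eta|+\sup|\xi|+\|d_A\xi\|\le C\|G(\xi,\eta)\| .
\]
As $G$ has index zero, it is uniformly invertible.

By the inverse function theorem there is $\rho_0>0$, independent of $\lambda$,
with the following property. If $\|c-b_\gamma\|<\rho_0$, then for a unique
small pair $(\xi,\eta)$ the difference $u=\exp(\xi)c-b_{\exp(\eta)\gamma}$
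satisfies $\delta^*u=0$ and $Lu=0$. If $c$ is a solution, then
$u=u_{\exp(\eta)\gamma}$.

\smallskip
\emph{Step 2: surjectivity.} Take solutions $c_j$ with $\lambda_j\to0$. By
$(*)$ and Lemma~\ref{models}, they converge to $b_1$ and $b_2$ with no loss of
energy. So their energy is small on $\{f\le r_0\}$, for a fixed small $r_0$.

In the cylindrical metric on this region, $|F^+|\le Cf^2$. Let $Q(t)$ be the
energy of $[-t,t]\times S^3$. The eigenvalues of $*d$ on coclosed $1$-forms on
$S^3$ have absolute value at least $2$. Hence the Chern--Simons functional of
a connection $B$ near the trivial one is at most $\frac23\|F_B\|^2$ in absolute
value. Stokes' theorem gives
\[
Q\le Cf^4+\tfrac23Q' ,
\]
and integrating from $t$ to the end of the region yields $Q\le Cf^{3/2}$. By
interior estimates, the curvature and its derivatives are $O(f^{3/4})$ in the
cylindrical metric.

Choose a Coulomb gauge on the central sphere and extend it by parallel
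transport. In this frame, and in the metric of $X_\lambda$, we have
$A=O(f^{-1/4})$ and $\phi=O(1)$, with the corresponding bounds on derivatives.
A subsequence of these frames converges on the punctured balls. The limits
differ from our fixed frames by maps $h_i$ with $|dh_i|=O(r^{-1/4})$, so $h_i$
has a limit at $x_i$. These two limits determine an element $\gamma$. Patching
the gauges at a small radius $\rho$, we obtain
$\|c_j-b_\gamma\|\le C\rho^{1/4}+o(1)$. By Step~1, $[c_j]$ is in the image of
our map for large $j$.

\smallskip
\emph{Step 3: injectivity.} Suppose that $b_\gamma+u_\gamma$ and
$b_{\gamma'}+u_{\gamma'}$ are equivalent. On each half the equivalence is an
automorphism of $E_i$ which moves the cut-off of $b_i$ by $O(\lambda^{1/2})$.
Integrating as in Step~1, we find that it is $1+O(\lambda^{1/2})$. So $\gamma'$
is close to $\gamma$, and the uniqueness in Step~1 gives $\gamma'=\gamma$.

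\smallskip
\emph{Step 4: the derivative.} For $0\le s\le1$, define $w$ and $G_s$ as in
Step~1, with $b_\gamma+su_\gamma$ in place of $b_\gamma$. Differentiating the
equations for $u_\gamma$ shows that its derivative in $\eta$ is
$O(\lambda^{1/2})$. So $G_s$ is close to $G$ and is invertible. The operator
$\delta^*\delta$ is also invertible, since $\phi\not\equiv0$. Given $\eta$,
solve $\delta^*w=0$ for $\xi$ and put $J_s\eta=Lw$. Then $J_s$ is a continuous
family of automorphisms of $\su(2)$.

For $s=1$, the element $-w\in\ker\cD$ represents the image of the tangent
vector $\dot\gamma=\eta\gamma$. Hence our map is a diffeomorphism, and $-J_1$
compares the two framings. For $s=0$, Green's formula on the two halves shows
that $\langle\eta,Lw\rangle$ is a fixed nonzero multiple of $\int|w|^2$. Thus
$J_0$ is definite for every $\gamma$, and is linearly homotopic to $\pm1$.
\end{proof}

We now show that this $3$-sphere cannot be removed.

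\begin{theorem}\label{nonempty}
For every parameter on $X$, the equations $(\ref{eq})$ have a solution of
charge at most $k$.
\end{theorem}

\begin{proof}
Suppose that some parameter has none. Join it to the parameter of
Proposition~\ref{glue} by a generic path which is constant near its ends.
Since $k<0$, all solutions have $\phi\not\equiv0$. The parametrized moduli
space of charge $k-j$ has dimension $4-6j$, so it is empty for $j>0$. By
Lemma~\ref{basic}, the one of charge $k$ is a compact orientable $4$-manifold
$\mathcal M$ with $\partial\mathcal M=SU(2)$. The gauge group acts freely, so
$\mathcal M$ carries a universal family of bundles and configurations. We
shall close up this family and apply Proposition~\ref{index}.

Let $\Delta\subset\CP$ be a closed ball, let $C$ be the closure of its
complement, and let $U=\cO(1)\oplus\cO(-1)$. Trivialize $\cO(1)$ over $\Delta$,
and trivialize the $SU(2)$-bundle $U$ over $C$. Since $c_2(U)=-1$, we may
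identify $\Delta$ with the unit ball of the quaternions in such a way that the
transition function $\gamma:\partial\Delta\to SU(2)$ is the identity.

On $\CP\times X_1$ consider
\[
\mathbb E_1=\big(\cO(1)\boxtimes\cO\big)\oplus\big(\cO(-1)\boxtimes H_1\big),
\]
with any family of configurations equal to $b_1$ over a neighborhood of
$\Delta$. For this bundle $n=-1$ and $z^2=\frac32H_1^2=\frac32(2-3a)$. So
(\ref{p1}) gives
\begin{equation}\label{side}
p_1(\operatorname{Ind}\cD)[\CP]=4a-6 .
\end{equation}
Add to this family of operators a family of linear maps $T$ from $\R^\nu$
which makes them onto. We take $T$ to vanish over $\Delta$ and to have image
supported away from $x_1$. The kernels form a vector bundle $I\to\CP$, equal to
$\R^\nu$ over $\Delta$, and $p_1(I)=4a-6$. Choose projections $\pi$ onto $I$
which are given by integration away from $x_1$, and which over $\Delta$ are the
projection to $\R^\nu$. Then $(\cD\oplus T,\pi)$ is invertible.

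Near $x_1$ the bundle $\mathbb E_1$ is the pull-back of $U$. Using the
trivialization of $U$ over $C$, we glue the family to $b_2$ as before. This
gives a family of configurations on $X_\lambda$, parametrized by $C$, which is
$b_\gamma$ on the boundary. In a collar we deform it linearly to
$b_\gamma+u_\gamma$. We may assume that $\lambda$ was chosen so small that, by
the remark after Lemma~\ref{linear}, $(\cD\oplus T,L,\pi)$ is invertible over
all of $C$.

We obtain a family over the closed manifold $P=\mathcal M\cup C$, which we
orient compatibly with $C\subset\CP$. Add to $\cD$ the derivative of $\Phi$
along the path of parameters, and the maps $T$, both extended by zero. The
resulting operators are onto. Their kernels form a bundle $\mathcal K$ which
is stably $\operatorname{Ind}\cD$, and
\[
\mathcal K|_{\mathcal M}=T\mathcal M\oplus\R^\nu,\qquad
\mathcal K|_C\cong\R\oplus\su(2)\oplus I .
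\]
The two descriptions are glued by the framing $L$ of $\partial\mathcal M$ and
by the identity of $\R^\nu$. Therefore
\begin{equation}\label{diff}
p_1(\mathcal K)[P]-p_1(TP)[P]=p_1(I)[\CP]-p_1(TC,L),
\end{equation}
where the last term is the Pontryagin number relative to the boundary framing.

By Proposition~\ref{glue}, we may compute this term with the framing
$v\mapsto v\gamma^{-1}$ of $T\Delta|_{\partial\Delta}$. Quaternionic
conjugation turns this clutching function into $v\mapsto\gamma v$, which is
that of $U$. So $T\Delta$ has relative Pontryagin number $p_1(U)=2$, and
\[
p_1(TC,L)=p_1(\CP)-2=1 .
\]
By (\ref{side}), the right side of (\ref{diff}) is $4a-7$. This is not
divisible by $3$, by (\ref{cong}). On the left side, $p_1(TP)[P]=3\sigma(P)$,
and $p_1(\mathcal K)[P]$ is divisible by $3$ by Proposition~\ref{index} and
(\ref{three}). This is a contradiction.
\end{proof}

\begin{theorem}\label{nosphere}
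If $(\ref{cong})$ holds, then for every $\ell\ge0$ the manifold
$E(a)\sharp\ell\CPb\sharp(S^2\times\Sigma_g)$ contains no smoothly embedded
sphere of positive square.
\end{theorem}

\begin{proof}
Suppose that there is such a sphere. We are free to increase $\ell$. By
blowing up points on the sphere, we may assume that its class $h$ has square
$1$. Since $\Sigma_g$ is aspherical, $h\cdot F_2=0$. Hence the integer
$m=\Lambda\cdot h$ does not depend on $N$. Orient the sphere so that $m\ge0$.

Blow up three more points, away from the sphere. The new exceptional classes
satisfy $\Lambda\cdot e_i=1$. Each class $2h\pm e_1\pm e_2\pm e_3$ is
represented by an embedded sphere of square $1$, namely the proper transform
of a conic, up to reflections in the $e_i$. So we can replace $m$ by any one
of $2m+3$, $2m+1$ and $2m-1$. Repeating this, we arrange that $m\ge6$ and that
$3$ divides $m$. The sphere gives a splitting $X=Y\sharp\CP$.

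On the summand $\CP$, the index at charge $k'$ is
\[
d=6k'+\tfrac12(m^2-1)-6 .
\]
This is an even integer, by the first expression in (\ref{dim}), and it is
congruent to $1$ modulo $3$. So there is a charge $k'$ with $d=-2$, and $k'<0$
because $m\ge6$. The indices on the two summands add up to $3$ less than the
index on $X$. Hence on $Y$ the index is $2$ at charge $k-k'$, and $-4$ at
charge $k-k'-1$. Now take $N$ so large that $k-k'-1<0$.

By Lemma~\ref{basic}, there are parameters, flat on a ball, for which $\CP$
has no solution of charge at most $k'$ and $Y$ has none of charge at most
$k-k'-1$. Any two charges with sum at most $k$ satisfy one of these two
bounds. By $(*)$, the sum $Y\sharp\CP$ with a small neck has no solution of
charge at most $k$. This contradicts Theorem~\ref{nonempty}.
\end{proof}

\begin{corollary}\label{genus}
Theorem~$\ref{nosphere}$ remains true if $S^2\times\Sigma_g$ is replaced by
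any oriented $S^2$-bundle over $\Sigma_{g'}$ with $g'\ge g$.
\end{corollary}

\begin{proof}
The two bundles over $\Sigma_{g'}$ are obtained from
$\sharp_{2g'}(S^1\times S^3)$ by surgery on a circle representing
$\prod_{i\le g'}[\alpha_i,\beta_i]$. Further surgery on circles representing
$\alpha_i$ and $\beta_i$, for all $i>g$, gives an $S^2$-bundle over
$\Sigma_g$. By general position these circles miss any given embedded sphere,
which therefore survives with the same square. Finally, the two bundles over
$\Sigma_g$ become diffeomorphic after one blow-up.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion is Corollary~\ref{genus} for $(a,g)=(2,1)$. For
$\ell\ge1$, Freedman's theorem (\cite{f}) shows that $K3\sharp\ell\CPb$ is
homeomorphic to $3\CP\sharp(19+\ell)\CPb$, so the two sums with $R$ are
homeomorphic. Their signature is nonzero, so a diffeomorphism between them
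would preserve orientation. But only the second one contains a sphere of
square $+1$.
\end{proof}

\section{More Examples}

The congruence (\ref{cong}) holds for $g=1$ when $a\equiv2$, and for $g=2$
when $a\equiv0\pmod3$. Corollary~\ref{genus} and Freedman's theorem therefore
give examples with arbitrarily large $b_2^+$.

\begin{theorem}
Let $a\ge2$, and let $R$ be an oriented $S^2$-bundle over $\Sigma_g$. Suppose
that either $a\equiv2\pmod3$ and $g\ge1$, or $a\equiv0\pmod3$ and $g\ge2$. Let
$\ell\ge0$, with $\ell\ge1$ if $a$ is even. Then $E(a)\sharp\ell\CPb\sharp R$
is homeomorphic, but not diffeomorphic, to
\[
(2a-1)\CP\sharp\,(10a-1+\ell)\CPb\sharp\, R .
\]
\end{theorem}

The ruled surface can also be replaced by other summands. For an element $w$
of a free group of rank $m$, let $Z_w$ be obtained from
$\sharp_m(S^1\times S^3)$ by surgery on a circle representing $w$, with either
framing. Up to copies of $S^1\times S^3$, the trivial word gives Wall's
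stabilization. The word $[\alpha,\beta]$ gives a ruled surface over the torus.

\begin{corollary}
Suppose that some epimorphism onto the free group on $\alpha,\beta$ sends $w$
to $[\alpha,\beta]$. Then $K3\sharp\CPb\sharp Z_w$ is homeomorphic, but not
diffeomorphic, to $3\CP\sharp20\CPb\sharp Z_w$.
\end{corollary}

\begin{proof}
By Nielsen's theorem there is a free basis of which the epimorphism sends two
elements to $\alpha,\beta$ and kills the others. Every change of basis is
realized by a diffeomorphism of $\sharp_m(S^1\times S^3)$. Surgery on the
other $m-2$ circles thus turns $Z_w$ into an $S^2$-bundle over the torus. We
conclude as in Corollary~\ref{genus} and Theorem~\ref{main}.
\end{proof}

\noindent{\em Remark.} The obstruction $4a-7$ vanishes modulo $3$ for $a=1$,
as it must, since $E(1)$ contains spheres of positive square. It gives no
information for $a\equiv1\pmod3$, and it does not decide Wall's question for a
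single $S^2\times S^2$. We have also distinguished only two smooth structures
on each manifold. It would be interesting to know whether infinitely many of
the smooth structures on $3\CP\sharp8\CPb$ found in \cite{p} remain distinct
after connected sum with $S^2\times T^2$.

\end{document}
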